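\documentclass[11pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\RR{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\EE{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\sE{\mathsf E}
\newcommand\bh{\mathbf h}
\newcommand\ii{\mathbf i}
\newcommand\cL{\mathcal L}
\newcommand\cJ{\mathcal J}
\newcommand\cG{\mathcal G}
\newcommand\Ow{O_{\mathrm w}}
\newcommand\av[1]{\langle #1\rangle}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\tr}{tr}

\begin{document}
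\title[Lecture-hall tableaux of arbitrary skew shape]{Fluctuations of Bounded Lecture-Hall Tableaux of Arbitrary Skew Shape}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider weighted bounded $n$-lecture hall tableaux of skew shape $\lambda/\mu$. Assuming only that the two rescaled boundaries are bounded and converge, we prove that the centered height function converges to the zero-boundary Gaussian free field on the liquid region, in the conformal structure given by the complex slope. The boundaries need no regularity, the liquid region need not be connected, and the bound and the weights are arbitrary. This extends a theorem of Li, Keating, and Prause, in which $\mu$ is empty and $\lambda$ is asymptotically a finite union of rectangles. We also obtain the fluctuations of uniform standard Young tableaux of arbitrary skew shape. The proof combines a resolvent identity for Jucys--Murphy elements with a barrier supplied by the FKG inequality.
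\end{abstract}

\maketitle

\section{Introduction}

Kenyon and Okounkov \cite{KO} described the limit shapes of dimer models by the complex Burgers equation. They predicted that the height fluctuations form a Gaussian free field (GFF) in the conformal structure defined by its solution. The prediction concerns general boundary conditions. In the presence of frozen regions, however, proofs have usually required an exact formula for the model or a polygonal boundary. This paper proves the prediction for bounded lecture hall tableaux with arbitrary boundary data at both ends.

\subsection*{The model and its height function}

Let $\mu\subset\lambda$ be partitions with at most $n$ parts, and let $c(i,j)=j-i$ be the content of a cell. An \emph{$n$-lecture hall tableau of shape $\lambda/\mu$ bounded by $t$} is a filling $L$ of $\lambda/\mu$ by integers such that the ratios $L(\square)/(n+c(\square))$ lie in $[0,t)$, decrease weakly along rows, and decrease strictly down columns. Write $\lfloor L\rfloor(\square)$ for the integer part of the ratio. Given weights $w_0,\dots,w_{t-1}\ge0$, not all zero, we sample $L$ with probability proportional to $\prod_\square w_{\lfloor L\rfloor(\square)}$. For $0\le\kappa\le t$, set
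\[
\lambda^{(\kappa)}:=\mu\cup\{\square:\lfloor L\rfloor(\square)\ge\kappa\},
\qquad
\mathsf s(\kappa):=\frac{w_\kappa+\dots+w_{t-1}}{w_0+\dots+w_{t-1}} .
\]
These tableaux correspond to $n$ non-intersecting paths with top boundary $\mu$ and bottom boundary $\lambda$ \cite{CK}. Just below height $\kappa$, the $i$th path lies in column $\lambda^{(\kappa)}_i+n-i$.

For a partition $\nu$ and an integer $c$, put
\[
H^\nu(c):=\#\{i\ge1:\nu_i-i\ge c\}=c_-+\#\{\square\in\nu:c(\square)=c\},
\]
where $c_-=\max(-c,0)$, and extend $H^\nu$ to $\RR$ by linear interpolation. For $c\ge-n$, the number $H^{\lambda^{(\kappa)}}(c)$ counts the paths at level $\kappa$ in columns $n+c$ and beyond. This is the height function. Our only hypothesis is the following.

\begin{assumption}\label{ass}
The partitions $\mu=\mu(n)\subset\lambda=\lambda(n)$ have at most $n$ parts, and $\lambda_1\le\Lambda n$ for a constant $\Lambda\ge1$. The functions $n^{-1}H^{\mu}(nx)$ and $n^{-1}H^{\lambda}(nx)$ converge pointwise to limits $\bh^-(x)$ and $\bh^+(x)$.
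\end{assumption}

The convergence always holds along a subsequence. The bound $t=t_n$ and the weights may depend on $n$ in any way.

\subsection*{Previous work and the obstacle for skew shapes}

Corteel, Keating, and Nicoletti \cite{CKN} studied the arctic curves of the model. Li, Keating, and Prause \cite{LKP} established the limit shape and the Burgers equation when $\mu=\varnothing$ and $t_n/n\to\alpha\in(0,\infty)$. They proved that polynomial observables of the height are asymptotically Gaussian. They identified the limit with the GFF when the limiting particle density of $\lambda$ is the indicator of finitely many intervals and the tail sums of the weights have a continuous, strictly decreasing profile.

As we recall in Lemma~\ref{lem:red}, the level partitions are snapshots of a Poissonized Young tableau in the sense of \cite{GR}, so the literature on standard tableaux is also relevant. For straight shapes, limit shapes were obtained in \cite{Bi98,PR,BBFM}, and Raposo \cite{Rap} proved that the fluctuations form a conditioned GFF. For skew shapes, Sun \cite{Sun} obtained the limit shape from a variational principle; see also \cite{Gord}. We know of no earlier fluctuation theorem for general skew shapes. For lozenge tilings, Huang \cite{Hu20,Hu26} proved convergence to the GFF for polygons, most recently for simply connected polygons with connected liquid region and no forced interior heights.

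The proof in \cite{LKP} uses the method of \cite{BG} and an explicit Schur generating function, which is available because $\mu$ is empty. With two general boundaries there is no comparable formula, the limit shape is not explicit, and the frozen boundary may be irregular.

\subsection*{Main results and method}

The natural coordinates are $(x,s)$, where $nx$ is the content and $s=\mathsf s(\kappa)$. Under Assumption~\ref{ass} we prove the following.

\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \emph{Burgers equation.} The limit shape $\bh$ has a continuous derivative $\rho=\partial_s\bh$ for $0<s<1$. It is smooth on the liquid region $\cL=\{\rho>0\}$, where its complex slope satisfies $u_s+uu_x=0$ (Theorem~\ref{thm:shape}). At finite $n$, the mean height solves the same equation with error $O(n^{-9/8})$ (Theorem~\ref{thm:mean}). This is smaller than the scale $n^{-1}$ of the fluctuations.

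\item \emph{Gaussian free field.} The field $\sqrt\pi\,(H-\EE H)$ converges to the zero-boundary GFF on $\cL$ with Dirichlet form
\[
\iint_{\cL}\frac{|\phi_s+u\phi_x|^2}{\Im u}\,dx\,ds .
\]
The convergence holds for continuous test functions on finitely many slices, with all exponential moments (Theorem~\ref{thm:gff}). It also holds for the whole two-dimensional field in a Sobolev space (Corollary~\ref{cor:lht}).

\item \emph{Standard tableaux.} The height fluctuations of a uniform standard Young tableau of shape $\lambda/\mu$ converge to this field conditioned to have integral zero on every slice (Corollary~\ref{cor:syt}).
\end{enumerate}

We follow Johansson \cite{Joh} in tilting the measure by an observable and computing the shift of the mean. By (i), this shift is harmonic in $\cL$ away from the tilted slices. The FKG inequality bounds it by a multiple of $s(1-s)\rho$, which vanishes on $\partial\cL$. The maximum principle then identifies the shift as a Green potential, with no analysis of the frozen boundary.

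For (i) we use Jucys--Murphy elements, whose connection with free probability is due to Biane \cite{Bi98}. Our guide is the Harish-Chandra--Itzykson--Zuber integral. There, Matytsin's Burgers equation \cite{Mat} is solved by a free Brownian bridge, and Guionnet \cite{Gui} used this to prove regularity. We find the same structure in the symmetric group. The resolvent proof of subordination is modeled on random matrix arguments such as \cite{HT}, and our use of Markov's inequality for polynomials follows an idea of \cite{CGTV}.

\medskip
\noindent\textbf{Organization of the paper.}
Section~\ref{sec:mean} derives the equation for the mean height. Section~\ref{sec:shape} treats the limit shape, and Section~\ref{sec:gff} treats the fluctuations. Appendix~\ref{app} states the standard results that we use.

\section{The Mean Height Function as $n\to\infty$}\label{sec:mean}

In this section we pass to continuous time, prove a comparison inequality, and study the mean height through the symmetric group. The main result is Theorem~\ref{thm:mean}. Throughout, $\hbar=1/n$ and $m=|\lambda/\mu|\le\Lambda n^2$. We write $\|f\|_\infty$ for the supremum of $|f|$ on $[-\Lambda,\Lambda]$, and $\dim(\lambda/\mu)$ for the number of standard tableaux of shape $\lambda/\mu$.

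A \emph{Poissonized tableau} is a uniformly random map $T:\lambda/\mu\to[0,1]$ that increases along rows and columns. Its values are $m$ independent uniform points, and their ranks form an independent uniform standard tableau. Put $\nu_s:=\mu\cup\{T\le s\}$.

\begin{lemma}\label{lem:red}
The sequences $(\lambda^{(\kappa)})_{0\le\kappa\le t}$ and $(\nu_{\mathsf s(\kappa)})_{0\le\kappa\le t}$ have the same law.
\end{lemma}

\begin{proof}
By \cite[Proposition~1.2]{CK}, a skew shape $\vartheta$ has $\frac{\dim\vartheta}{|\vartheta|!}\prod_{\square\in\vartheta}(n+c(\square))$ lecture hall tableaux bounded by $1$. Fix the level partitions and put $\vartheta_\kappa=\lambda^{(\kappa)}/\lambda^{(\kappa+1)}$. Subtracting $\kappa(n+c(\square))$ on $\vartheta_\kappa$ splits $L$ into arbitrary tableaux bounded by $1$. The probability of these level partitions is therefore proportional to $\prod_\kappa w_\kappa^{|\vartheta_\kappa|}\dim\vartheta_\kappa/|\vartheta_\kappa|!$. So is the volume of the corresponding set of maps $T$.
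\end{proof}

Define
\[
h_n(x,s):=\hbar H^{\nu_s}(nx),\qquad \bar h_n:=\EE h_n,\qquad
F_s(f):=\hbar^2\sum_{\square\in\nu_s}f(\hbar c(\square)).
\]
With $f^\flat(x):=\int_{-1}^1f(x+\hbar y)(1-|y|)\,dy$, we have
\begin{equation}\label{eq:flat}
\int f(x)\bigl(h_n(x,s)-x_-\bigr)dx=F_s(f^\flat).
\end{equation}
The map $f\mapsto f^\flat$ preserves the degree of a polynomial, and $f^\flat=f+O(\hbar^2\|f''\|_\infty)$ at the points $\hbar c(\square)$.

\begin{lemma}[Comparison]\label{lem:comp}
Let $X=n\sum_{r=1}^kF_{s_r}(f_r)$, where $s_r\in[0,1]$ and the $f_r$ are real with $|f_r(\hbar c(\square))|\le a_r$ on $\lambda$. Put $a=\sum a_r$, and let $\PP^X$ be the probability measure proportional to $e^X\PP$. Define $s^\pm$ by $\frac{s^\pm}{1-s^\pm}=e^{\pm\hbar a}\frac{s}{1-s}$, with $1^\pm=1$. Then
\begin{equation}\label{eq:comp}
\bar h_n(x,s^-)\le\EE^Xh_n(x,s)\le\bar h_n(x,s^+),
\end{equation}
and
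\begin{equation}\label{eq:subg}
\EE\, e^{X-\EE X}\le e^{\Lambda a^2/4}.
\end{equation}
\end{lemma}

\begin{proof}
Under $\PP^X$, the density of $T$ is proportional to
\begin{equation}\label{eq:dens}
\mathbf 1_{\{T\text{ increasing}\}}\prod_{\square}\exp\Bigl(\hbar\sum_rf_r(\hbar c(\square))\mathbf 1_{\{T(\square)\le s_r\}}\Bigr).
\end{equation}
Increasing maps are closed under maximum and minimum, so Lemma~\ref{lem:an}(a) applies to every such density. Let $X^\pm$ be obtained by replacing each $f_r$ by the constant $\pm a_r$. The functions $X^+-X$, $X-X^-$, and $h_n(x,s)$ decrease in $T$. Hence $\EE^{X^-}h_n\le\EE^Xh_n\le\EE^{X^+}h_n$.

Under $\PP^{X^\pm}$ all cells carry the same weight function $e_\pm$, and any two of its values have ratio at most $e^{\hbar a}$. The time change $\psi_\pm(s)=\int_0^se_\pm/\int_0^1e_\pm$ makes $T$ uniform again, and $s^-\le\psi_\pm(s)\le s^+$. This proves \eqref{eq:comp}.

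We have $s^+-s^-\le\hbar a/2$, and the expected number of entries in $[s^-,s^+]$ is $m(s^+-s^-)$. Summing \eqref{eq:comp} over contents gives $|\EE^XX-\EE X|\le\Lambda a^2/2$. Applied to $yX$, this bounds the derivative of $\log\EE e^{y(X-\EE X)}$ by $y\Lambda a^2/2$. Integration over $0\le y\le1$ gives \eqref{eq:subg}.
\end{proof}

We shall restrict tableaux to time intervals, so we must allow random boundaries.

\begin{definition}
An \emph{ensemble} is a random pair $\mu\subset\lambda$, with at most $n$ parts and $\lambda_1\le\Lambda n$, together with a conditionally uniform Poissonized tableau of shape $\lambda/\mu$. It is \emph{$K$-concentrated} if $\operatorname{Var}F_s(f)\le K\hbar^2\|f\|_\infty^2$ for all $f$ and all $s\in[0,1]$.
\end{definition}

By \eqref{eq:subg}, a deterministic pair is $K$-concentrated with $K=K(\Lambda)$. For the rest of this section we fix a $K$-concentrated ensemble.

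\medskip
\noindent\textbf{Operators.}
Given $(\mu,\lambda)$, let $I_0=\{1,\dots,|\mu|\}$ and $I_1=\{|\mu|+1,\dots,|\lambda|\}$. Let $\tau_{ij}$ be the transposition $(i\,j)$, acting in the irreducible unitary representation $V^\lambda$ of $\mathfrak S_{|\lambda|}$. For $\theta\in\RR^{|\lambda|}$ and a family of operators $P=(P_i)$, put
\[
Y_i[\theta]:=\hbar\sum_{k\ne i}\theta_k\tau_{ik},
\qquad
\av P_\alpha:=\hbar^2\sum_{i\in I_\alpha}P_i\quad(\alpha=0,1).
\]
Lemma~\ref{lem:jm}(a) and convexity give $\|Y_i[\theta]\|\le\Lambda$ for $\theta\in[0,1]^{|\lambda|}$.

Fix $s\in(0,1)$ and write $q=s(1-s)$. Let $\epsilon_k=1$ on $I_0$, and let $(\epsilon_k)_{k\in I_1}$ be independent Bernoulli variables of mean $s$. Their expectation is denoted by $\EE_\epsilon$. Set
\begin{gather*}
A_i=Y_i[\mathbf 1_{I_0}],\qquad D_i=Y_i[\mathbf 1_{I_1}],\qquad
J_i=Y_i[\epsilon],\qquad Y_i=\EE_\epsilon J_i=A_i+sD_i,\\
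G_i(z)=(z-J_i)^{-1},\qquad R_i(\omega)=(\omega-Y_i)^{-1}.
\end{gather*}

Let $\tr$ be the normalized trace of the compression to the $\mu$-isotypic subspace of $V^\lambda$ for $\mathfrak S_{I_0}$. Let $\sE$ be the average of $\tr$ over $\epsilon$ and $(\mu,\lambda)$. Put $\|U\|_2^2=\sE\,U^*U$ and $\sd U=\|U-\sE U\|_2$. We use these seminorms only for operators that commute with $\mathfrak S_{I_0}$. These include $\av P_\alpha$, and $P_l$ for $l\in I_1$, whenever $P$ is a product of the families above. On such operators $\tr$ is a tracial state. In particular, $|\sE UV-\sE U\,\sE V|\le\sd U\cdot\sd V$.

For $0<\eta\le1$, the symbol $O_\eta(\delta)$ denotes a number or an operator of norm at most $C\eta^{-C}\delta$. Here $C$ depends only on $\Lambda$, $K$, and the number of factors in the products involved. All resolvents are evaluated at distance at least $\eta$ from $\RR$. The errors to be estimated are a priori $O_\eta(1)$, so we may always assume that $\hbar$ is at most a small constant times a fixed large power of $\eta$.

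We now relate these operators to the tableau. Let $S=\{i:\epsilon_i=1\}$. By the branching rule, given $S$, the $\mathfrak S_S$-isotypic component of type $\nu$ has weight $\dim(\nu/\mu)\dim(\lambda/\nu)/\dim(\lambda/\mu)$ under $\tr$. Hence under $\sE$ the type has the law of $\nu_s$, and the operator $\mathbf F(S,f)$ of Lemma~\ref{lem:jm} has the law of $F_s(f)$. Differentiating the Bernoulli expectation and using Lemma~\ref{lem:jm}(a), we obtain
\begin{equation}\label{eq:russo}
\frac{d}{ds}\EE_\epsilon\mathbf F(S,f)=\EE_\epsilon\av{f(J)}_1 .
\end{equation}
If $f$ is a polynomial of degree $N$, then $f(J_i)$ has degree at most $N$ in $\epsilon$. Therefore
\begin{equation}\label{eq:poly}
\EE_\epsilon\mathbf F(S,f)\text{ and }\EE F_s(f)\text{ are polynomials in $s$ of degree at most }N+1 .
\end{equation}

By Lemma~\ref{lem:jm}(b), the operator $\mathbf W=z-\hbar^2\sum_i\epsilon_iG_i(z)$ has the law of $W_{\nu_s}(z)$. Since $G_i$ does not depend on $\epsilon_i$,
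\begin{equation}\label{eq:W}
\EE_\epsilon\mathbf W=z-\EE_\epsilon\av G_0-s\,\EE_\epsilon\av G_1 .
\end{equation}
For $\Im z\ge\eta$ we have $\Im W_\nu(z)\ge\eta$ and $|W_\nu(z)|\le|z|+\Lambda/\eta$. With principal logarithms,
\[
\log W_{\nu_s}(z)=\log z+F_s(f_z),\qquad
f_z(x)=\hbar^{-2}\log\Bigl(1-\frac{\hbar^2}{(z-x)^2}\Bigr),
\]
because both sides are holomorphic on $\HH$ and agree near $\ii\infty$. Here $\|f_z\|_\infty=O_\eta((1+|z|)^{-2})$. Concentration and Taylor's formula for the exponential give
\begin{equation}\label{eq:Wconc}
\sd\mathbf W=O_\eta(\hbar),\qquad
\sE\mathbf W=\exp\bigl(\EE\log W_{\nu_s}(z)\bigr)+O_\eta(\hbar^2).
\end{equation}

A \emph{letter} is a family of the form $Y_i[\theta]$ or $(z-Y_i[\theta])^{-1}$ with $\theta\in[0,1]^{|\lambda|}$. A \emph{word} is a product of letters with a common index. For $i\ne j$, a \emph{mixed word} $U_{ij}$ is a product of letters with index $i$, letters with index $j$, and copies of $\tau=\tau_{ij}$. It is even or odd according to the number of copies of $\tau$. The formal rules
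\begin{equation}\label{eq:rules}
\tau P_i\to P_j\tau,\qquad \tau P_j\to P_i\tau,\qquad Q_jP_i\to P_iQ_j,\qquad\tau^2\to1
\end{equation}
turn an even mixed word into a product $P_iQ_j$ of two words, which we call its \emph{sorted form}.

\begin{lemma}[Sums of mixed words]\label{lem:word}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $U_{ij}$ is odd and the real numbers $c_j$ are bounded, then $\hbar^2\sum_{j\ne i}c_jU_{ij}=O_\eta(\hbar)$.
\item If $U_{ij}$ is even with sorted form $P_iQ_j$, then
\[
\hbar^2\sum_{j\in I_\alpha\setminus\{i\}}U_{ij}
=P_i\av Q_\alpha+O_\eta(\hbar^2)=\av Q_\alpha P_i+O_\eta(\hbar^2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For $k\ne i,j$ we have $\tau\tau_{ik}=\tau_{jk}\tau$ and
\[
[\tau_{ik},\tau_{jk}]=-[\tau,\tau_{jk}]=-[\tau_{ik},\tau]=\tau(\tau_{ik}-\tau_{jk}).
\]
Consequently $\tau Y_i[\theta]-Y_j[\theta]\tau=\hbar(\theta_j-\theta_i)$ and
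\begin{equation}\label{eq:comm}
\bigl[Y_i[\theta],Y_j[\theta']\bigr]
=\hbar^2\tau\sum_{k\ne i,j}(\theta_k\theta_k'-\theta_j\theta_k'-\theta_i'\theta_k)(\tau_{ik}-\tau_{jk}).
\end{equation}
For $R_i=(z-Y_i[\theta])^{-1}$ and any operator $U$, it follows that
\begin{equation}\label{eq:res}
\tau R_i-R_j\tau=\hbar(\theta_j-\theta_i)R_jR_i,
\qquad [R_i,U]=R_i\bigl[Y_i[\theta],U\bigr]R_i .
\end{equation}
Up to $O(\hbar^2)$, the right side of \eqref{eq:comm} is $\hbar\tau$ times a bounded real combination of letters with weights $\theta\theta'$, $\theta$, and $\theta'$. Thus applying a rule in \eqref{eq:rules} to single letters changes a mixed word by $\hbar$ times a combination of mixed words of the opposite parity, plus $O_\eta(\hbar^2)$. The list of these words does not depend on $(i,j)$, and their coefficients are real and bounded.

An odd word therefore equals $P_i\tau Q_i+O_\eta(\hbar)$ for some words $P,Q$. There are $O(\hbar^{-2})$ indices $j$, so the sum in (a) is $\hbar P_iY_i[c]Q_i+O_\eta(\hbar)=O_\eta(\hbar)$. For an even word, the difference $U_{ij}-P_iQ_j$ is $\hbar$ times a combination of odd words, plus $O_\eta(\hbar^2)$. Part (a) gives the first equality in (b). The second follows by applying the first to $Q_jP_i$.
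\end{proof}

Put $\gamma_\alpha(\omega)=\sE\av{R(\omega)}_\alpha$. This is the Stieltjes transform of a positive measure on $[-\Lambda,\Lambda]$ of mass at most $\Lambda$. Let
\[
Z(\omega)=\omega+q\gamma_1(\omega),\qquad
\mathcal U_\eta=\{\omega\in\HH:\Im Z(\omega)\ge\eta\},
\]
and let $\Omega$ be the inverse of $Z$ provided by Lemma~\ref{lem:biane}.

\begin{lemma}[Subordination]\label{lem:sub}
For $\alpha\in\{0,1\}$, $\omega\in\mathcal U_\eta$, and $\Im z\ge\eta$,
\[
\sd\av{R(\omega)}_\alpha=O_\eta(\hbar),\qquad
\sE\av{G(z)}_\alpha=\gamma_\alpha(\Omega(z))+O_\eta(\hbar^2).
\]
\end{lemma}

\begin{proof}
Put $\omega_1=z-q\,\sE\av G_1$, so that $\Im\omega_1\ge\eta$. In this proof $R$ without an argument means $R(\omega_1)$.

\emph{Step 1: concentration of $\av G_\alpha$.}
Let $f$ be a polynomial of degree $N$. By \eqref{eq:poly}, $\EE_\epsilon\mathbf F(S,f)-\EE F_s(f)$ is a polynomial in $s$ of degree at most $N+1$. By Jensen's inequality its $2$-norm is at most $\sqrt K\hbar\|f\|_\infty$ on $[0,1]$. Lemma~\ref{lem:an}(b) and \eqref{eq:russo} give
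\[
\sd\EE_\epsilon\av{f(J)}_1\le2(N+1)^2\sqrt K\,\hbar\|f\|_\infty .
\]
Expanding $(z-x)^{-1}$ in Chebyshev polynomials, we get $\sd\EE_\epsilon\av G_1=O_\eta(\hbar)$. The same bound for $\EE_\epsilon\av G_0$ follows from \eqref{eq:W} and \eqref{eq:Wconc}.

For $l\in I_1\setminus\{i\}$, the resolvent expansion gives
\begin{equation}\label{eq:flip}
G_i|_{\epsilon_l=1}-G_i|_{\epsilon_l=0}
=\hbar G_i\tau_{il}G_i+\hbar^2(1-2\epsilon_l)G_i\tau_{il}G_i\tau_{il}G_i+O_\eta(\hbar^3).
\end{equation}
Let $k\in\{0,1\}$. By Lemma~\ref{lem:word}(a), with the sum taken over $i$, changing one $\epsilon_l$ changes $\av{R^kG}_\alpha$ by $O_\eta(\hbar^2)$. The Efron--Stein inequality yields
\begin{equation}\label{eq:ES}
\bigl\|\av{R^kG}_\alpha-\EE_\epsilon\av{R^kG}_\alpha\bigr\|_2=O_\eta(\hbar).
\end{equation}
In particular $\sd\av G_\alpha=O_\eta(\hbar)$.

\emph{Step 2: the self-consistent equation.}
For any function $\Phi$ of $\epsilon$, we have $\EE_\epsilon(\epsilon_l-s)\Phi=q\,\EE_\epsilon(\Phi|_{\epsilon_l=1}-\Phi|_{\epsilon_l=0})$. Multiply \eqref{eq:flip} on the left by $\hbar\tau_{il}$ and sum over $l$. The first term becomes even, with sorted form $G_iG_l$, and the second becomes odd. By Lemma~\ref{lem:word},
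\[
\EE_\epsilon(J_i-Y_i)G_i=q\,\EE_\epsilon\av G_1G_i+O_\eta(\hbar^2).
\]
With $\mathring G=\av G_1-\sE\av G_1$, this reads $(\omega_1-Y_i)\EE_\epsilon G_i=1+q\,\EE_\epsilon\mathring GG_i+O_\eta(\hbar^2)$. Multiply by $R_i^{k+1}$, commute it past $\mathring G$ using Lemma~\ref{lem:word}(b), and sum over $i$:
\begin{equation}\label{eq:sc}
\EE_\epsilon\av{R^kG}_\alpha=\av{R^{k+1}}_\alpha+q\,\EE_\epsilon\bigl[\mathring G\av{R^{k+1}G}_\alpha\bigr]+O_\eta(\hbar^2).
\end{equation}
By Step 1, the term containing $\mathring G$ has $2$-norm $O_\eta(\hbar)$.

\emph{Step 3: first-order estimate.}
Take $k=0$ in \eqref{eq:sc}. We find $\sd\av R_\alpha=O_\eta(\hbar)$ and $Z(\omega_1)=z+O_\eta(\hbar)$. Hence $\Im Z(\omega_1)\ge\eta/2$, and Lemma~\ref{lem:biane} gives $\omega_1=\Omega(Z(\omega_1))=\Omega(z)+O_\eta(\hbar)$. Every point of $\mathcal U_\eta$ has the form $\Omega(z)$ with $\Im z\ge\eta$, so the first assertion follows.

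\emph{Step 4: second-order estimate.}
Since $|Z'|\le C\eta^{-2}$ for $\Im\omega\ge\eta/2$, a disk of radius $c\eta^3$ about $\omega_1$ lies in $\mathcal U_{\eta/4}$. Cauchy's formula gives $\sd\av{R^2}_\alpha=O_\eta(\hbar)$. Now \eqref{eq:sc} and \eqref{eq:ES} with $k=1$ give $\sd\av{RG}_\alpha=O_\eta(\hbar)$. As $\sE\mathring G=0$, it follows that $\sE[\mathring G\av{RG}_\alpha]=O_\eta(\hbar^2)$. Thus \eqref{eq:sc} with $k=0$ gives $\sE\av G_\alpha=\gamma_\alpha(\omega_1)+O_\eta(\hbar^2)$. As in Step 3, this implies $\omega_1=\Omega(z)+O_\eta(\hbar^2)$, and the second assertion follows.
\end{proof}

The next identity is the source of the Burgers equation. For $R=R(\omega)$, put
\[
\Gamma_\alpha=\av R_\alpha,\qquad \Pi_\alpha=\av{RR^*}_\alpha,\qquad
\Delta=\av{R^*DR}_1,\qquad\Theta=\av{RDR^*}_0,
\]
and write $p_\alpha=\sE\Pi_\alpha$ and $d=\sE\Delta$. Note that $\Gamma_\alpha^*-\Gamma_\alpha=2\ii(\Im\omega)\Pi_\alpha$.

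\begin{lemma}[Resolvent identity]\label{lem:id}
For $\Im\omega\ge\eta$,
\begin{equation}\label{eq:id}
\begin{split}
(1-q\Pi_1)\Theta={}&\omega\Pi_1-\Gamma_1^*-s\bigl(1+(1-s)\Pi_0\bigr)\Delta\\
&-\Pi_1\bigl((1-s)\Gamma_0+s\Gamma_0^*\bigr)-(1-2s)\Pi_0\Gamma_1^*+O_\eta(\hbar^2).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
Let $k\in I_0$, $l\in I_1$, $\tau=\tau_{kl}$, and $B=A+D$. The weights $\theta_j$ of $Y$ take the values $1$ and $s$, and in both cases $\theta_j(\theta_j-1-s)=-s$. Hence \eqref{eq:comm} gives $[Y_k,Y_l]=s\hbar(B_k-B_l)\tau$, and
\[
[R_k,R_l^*]=R_kR_l^*[Y_k,Y_l]R_l^*R_k=s\hbar\,R_kR_l^*(B_k-B_l)\tau R_l^*R_k .
\]
By \eqref{eq:res},
\[
\tau R_k^*=R_l^*\tau-\hbar(1-s)R_l^*R_k^*,\qquad
R_k\tau=\tau R_l-\hbar(1-s)R_kR_l .
\]
These three relations give the exact identity
\[
R_k\tau R_k^*=R_l^*\tau R_l-\hbar(1-s)\bigl(R_l^*R_kR_l+R_kR_l^*R_k^*\bigr)
+s\hbar\,R_kR_l^*(B_k-B_l)\tau R_l^*R_k\tau .
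\]
Multiply by $\hbar^3$, sum over $k$ and $l$, and apply Lemma~\ref{lem:word}(b):
\begin{align*}
\Theta={}&\av{R^*AR}_1-(1-s)(\Gamma_0\Pi_1+\Pi_0\Gamma_1^*)\\
&+s\bigl(\av{RBR^*}_0\Pi_1-\Pi_0\av{R^*BR}_1\bigr)+O_\eta(\hbar^2).
\end{align*}
Substitute $A=Y-sD$, $B=Y+(1-s)D$, and $RYR^*=R^*YR=\omega RR^*-R^*$. Averages of words commute up to $O_\eta(\hbar^2)$ by Lemma~\ref{lem:word}(b), so we obtain \eqref{eq:id}.
\end{proof}

When $Z(\omega)$ is real and $\omega$ is not, we have $qp_1=1$. The unknown $\Theta$ then drops out of the averaged identity. Define
\[
W_n(z)=z-\gamma_0(\Omega(z))-s\gamma_1(\Omega(z)),
\]
and, for real $x$ with $\omega=\Omega(x)\in\HH$,
\[
u_n(x)=qd(\omega)+(1-2s)\Re\gamma_1(\omega)+\ii\,\frac{\Im\omega}{q}.
\]

\begin{lemma}[Closure relation]\label{lem:clo}
Fix $c>0$. If $x\in\RR$, $\Im\Omega(x)\ge c$, and $c\le s\le1-c$, then
$\Im\bigl(u_n(x)\overline{W_n(x)}\bigr)=O(\hbar^{9/8})$. The constant depends only on $c$, $\Lambda$, and $K$.
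\end{lemma}

\begin{proof}
\emph{Step 1: $\sd\Delta=O_\eta(\hbar^{1/4})$ on $\mathcal U_\eta$.}
Let $P,Q$ be words in $D,R,R^*$, and let $U=\av{PQ-QP}_1$. The trace property and Lemma~\ref{lem:word}(b) give
\begin{equation}\label{eq:cyc}
\|U\|_2^2=\sE\Bigl(\hbar^2\sum_{l\in I_1}[U^*,P_l]Q_l\Bigr)=O_\eta(\hbar^2).
\end{equation}
Fix $\omega\in\mathcal U_\eta$ and replace $s$ by $s+\hbar^{1/2}$. Then $Z(\omega)$ changes by $O_\eta(\hbar^{1/2})$, so Lemma~\ref{lem:sub} applies at both times. The operator $\av R_1$ changes by $\hbar^{1/2}\av{RDR}_1+O_\eta(\hbar)$. Hence $\sd\av{RDR}_1=O_\eta(\hbar^{1/2})$, and by \eqref{eq:cyc} the same holds for $\av{DR^2}_1$.

The vertical ray above $\omega$ lies in $\mathcal U_\eta$, since both factors of $\Im Z=(1-qp_1)\Im\omega$ increase along it. From $R(\omega)=\ii\int_0^\infty R(\omega+\ii y)^2dy$ we obtain
\[
\sd\av{DR}_1\le\int_0^\infty\min\bigl(O_\eta(\hbar^{1/2}),Cy^{-2}\bigr)dy=O_\eta(\hbar^{1/4}).
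\]
By \eqref{eq:cyc}, $\Delta$ differs from $(\av{DR}_1^*-\av{DR}_1)/(2\ii\Im\omega)$ by $O_\eta(\hbar)$ in $2$-norm. This proves the claim.

\emph{Step 2: factorization.}
Let $\omega_0=\Omega(x)$. Since $qp_1(\omega_0)=1$, the point $\omega_0$ lies in a bounded set. For $0<y\le1$ and $|\xi|\le\Lambda$, we therefore have $|\omega_0+\ii y-\xi|^2\ge(1+c'y)|\omega_0-\xi|^2$. Thus at $\omega=\omega_0+\ii y$ both $1-qp_1$ and $\Im Z$ are at least $\eta:=c''y$.

At this point the operators $\Gamma_\alpha$ and $\Pi_\alpha$ have $\sd=O_\eta(\hbar)$, and $\sd\Delta=O_\eta(\hbar^{1/4})$. Solving \eqref{eq:id} for $(1-qp_1)\Theta$ shows that $\sd\Theta=O_\eta(\hbar^{1/4})$. Let $e(y)$ be the right side minus the left side of \eqref{eq:id}, with the error omitted and each of $\Gamma_\alpha,\Gamma_\alpha^*,\Pi_\alpha,\Delta,\Theta$ replaced by its mean. Every product of two operators in \eqref{eq:id} has a factor $\Pi_\alpha$. Hence
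\[
|e(y)|\le Cy^{-C}\hbar^{5/4}.
\]

\emph{Step 3: extrapolation.}
Since $\Im\omega_0\ge c$, each derivative of $e$ is bounded on $[0,1]$ uniformly in $n$. For fixed $N$,
\[
e(0)=\sum_{k=1}^N(-1)^{k-1}\binom Nke(ky)+O(y^N).
\]
Taking $y=\hbar^{1/(8C)}$ and $N\ge9C$ gives $e(0)=O(\hbar^{9/8})$.

Finally, write $\omega_0=a+\ii b$. At this point $p_1=1/q$, $\Im\gamma_\alpha=-bp_\alpha$, and $W_n=\omega_0-\gamma_0-s^2\gamma_1$. Therefore
\begin{equation}\label{eq:ImW}
\Im W_n=\frac{b}{1-s}\bigl(1+(1-s)p_0\bigr)\ge b,
\end{equation}
and
\[
\frac{\Im(u_n\overline{W_n})}{b}
=p_1(a-\Re\gamma_0)-\Re\gamma_1-s\bigl(1+(1-s)p_0\bigr)d-(1-2s)p_0\Re\gamma_1 .
\]
The right side is $\Re e(0)$.
\end{proof}

Let $\mathcal S=\bigl((0,\infty)\times(0,1)\bigr)\cup\bigl(\{0\}\times[0,1]\bigr)$. On $\mathcal S$, define
\[
\cJ(\rho,\sigma)=\pi\rho^2\cot(\pi\sigma)\quad(\rho>0),\qquad\cJ(0,\sigma)=0 .
\]
We say that distributions on an open set $U$ are $\Ow(\delta_n)$ if, for some $k$ and $C$, their pairings with every $g\in C_c^\infty(U)$ are bounded by $C\delta_n\|g\|_{C^k}$.

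\begin{theorem}\label{thm:mean}
Consider a sequence of $K$-concentrated ensembles with $\bar h_n\to\bh$ uniformly. Put $\rho=\partial_s\bh$ and $\sigma=-\partial_x\bh$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The function $\rho$ is continuous on $\RR\times(0,1)$, and $\pi\rho\le\sqrt{\Lambda/(s(1-s))}$. On $\cL=\{\rho>0\}$, the function $\bh$ is smooth and $0<\sigma<1$. The function $\cJ(\rho,\sigma)$ is locally bounded, and
\begin{equation}\label{eq:pde}
\partial_s\rho+\partial_x\cJ(\rho,\sigma)=0\qquad\text{in }\mathcal D'(\RR\times(0,1)).
\end{equation}
\item Along a subsequence, for every open $U\Subset\cL$ there are smooth functions $\rho_n\to\rho$ and $\sigma_n\to\sigma$, converging uniformly on $U$ with all derivatives, such that
\begin{gather}
\partial_s\bar h_n=\rho_n+\Ow(\hbar^2),\qquad-\partial_x\bar h_n=\sigma_n+\Ow(\hbar^2),\label{eq:app}\\
\partial_s\rho_n+\partial_x\cJ(\rho_n,\sigma_n)=\Ow(\hbar^{9/8}).\label{eq:pden}
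\end{gather}
\end{enumerate}
\end{theorem}

\begin{proof}
Put $v(\omega)=\sE\av{DR}_1$. By the trace property,
\begin{equation}\label{eq:v}
\partial_s\gamma_1=-\partial_\omega v,\qquad\Im v=-d\,\Im\omega,\qquad|d|\le\Lambda p_1 .
\end{equation}
The functions $\gamma_0,\gamma_1,v$ and all their derivatives are bounded on compact subsets of $\HH\times[0,1]$, uniformly in $n$. Pass to a subsequence along which they converge smoothly. The limit of $\gamma_1$ is again a Stieltjes transform as in Lemma~\ref{lem:biane}. We write $Z_n,\Omega_n$ at finite $n$ and $Z_\infty,\Omega_\infty$ in the limit. Set
\[
g_n(z)=\gamma_1(\Omega_n(z))=\frac{z-\Omega_n(z)}q,\qquad
\rho_n(x)=\frac{\Im\Omega_n(x)}{\pi q},\qquad
\sigma_n(x)=\frac{\arg W_n(x)}\pi ,
\]
where $\sigma_n$ is used only on $\{\rho_n>0\}$.

\emph{Regularity.}
If $z\in\HH$ and $s_n\to s\in(0,1)$, Hurwitz's theorem gives $\Omega_n(z,s_n)\to\Omega_\infty(z,s)$. By Lemma~\ref{lem:biane}, the functions $\Im\Omega_n$ are equicontinuous in $z$ up to the real axis. Hence $\rho_n$ converges locally uniformly on $\RR\times(0,1)$ to a continuous function $\rho_\infty$, and $\pi\rho_\infty\le|g_\infty|\le\sqrt{\Lambda/q}$. At a point where $\rho_\infty>0$, the same lemma gives $Z_\infty'\ne0$. By the implicit function theorem, $\Omega_n$ extends smoothly to a fixed neighborhood of that point and converges there with all derivatives. So do $\rho_n$, $u_n$, $W_n$, and $\sigma_n$. By \eqref{eq:ImW}, $0<\sigma_\infty<1$.

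\emph{Comparison with the mean height.}
Equations \eqref{eq:flat} and \eqref{eq:russo}, together with Lemma~\ref{lem:sub}, give
\[
\int\frac{\partial_s\bar h_n(x,s)}{z-x}\,dx=g_n(z)+O_\eta(\hbar^2).
\]
Likewise \eqref{eq:W} gives $\sE\mathbf W=W_n(z)+O_\eta(\hbar^2)$. We have $\Im W_n\ge\eta$ and $f_z=-(z-x)^{-2}+O_\eta(\hbar^2)$. Taking logarithms in \eqref{eq:Wconc} and integrating by parts in \eqref{eq:flat}, we obtain
\[
\log z+\int\frac{\partial_x(\bar h_n-x_-)}{z-x}\,dx=\log W_n(z)+O_\eta(\hbar^2).
\]
Apply Lemma~\ref{lem:an}(c) to both relations and take imaginary parts. This gives \eqref{eq:app}, with the first relation valid locally on the whole strip. In particular $\rho=\rho_\infty$, and $\sigma=\sigma_\infty$ on $\cL$.

\emph{The equation.}
Differentiate $g_n=\gamma_1(z-qg_n,s)$ and use \eqref{eq:v}. This gives the exact conservation law
\[
\partial_sg_n+\partial_zj_n=0,\qquad j_n=v(\Omega_n)+\tfrac12(1-2s)g_n^2 ,
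\]
and $|\Im j_n|\le(\Lambda+|g_n|)|\Im g_n|$. At a real point with $\rho_n>0$ we have $\Im g_n=-\pi\rho_n$ and $\Im j_n=-\pi\rho_n\Re u_n$. By Lemma~\ref{lem:clo} and \eqref{eq:ImW},
\[
\rho_n\Re u_n=\cJ(\rho_n,\sigma_n)+O(\hbar^{9/8})\qquad\text{uniformly on }U .
\]
This proves \eqref{eq:pden}. The conservation law and the bound on $\Im j_n$ also hold for $n=\infty$. As $\Im z\downarrow0$, the function $-\Im j_\infty/\pi$ is locally bounded. It tends to $\cJ(\rho,\sigma)$ on $\cL$ and to zero off $\cL$. Dominated convergence gives \eqref{eq:pde}.
\end{proof}

\section{Limit Shape and Complex Burgers Equation for Skew Shapes}\label{sec:shape}

In this section we show that \eqref{eq:pde} determines the limit shape, and we introduce the complex slope. The main result is Theorem~\ref{thm:shape}. The existence of a limit shape is due to Sun \cite{Sun}. We include a short independent proof because we need the regularity in Theorem~\ref{thm:mean}.

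For $\rho>0$ and $0<\sigma<1$, define the \emph{complex slope}
\begin{equation}\label{eq:u}
u=\pi\rho\bigl(\cot(\pi\sigma)+\ii\bigr).
\end{equation}
Then
\begin{equation}\label{eq:dJ}
\Im u=\pi\rho,\quad\arg u=\pi\sigma,\quad\cJ=\rho\Re u,\quad
\partial_\rho\cJ=2\Re u,\quad\partial_\sigma\cJ=-|u|^2 .
\end{equation}

\begin{lemma}\label{lem:uniq}
Two limits $\bh,\bh'$ as in Theorem~\ref{thm:mean} that agree at $s=0$ and at $s=1$ are equal.
\end{lemma}

\begin{proof}
We first check that
\[
(\rho-\rho')^2-\bigl(\cJ(\rho,\sigma)-\cJ(\rho',\sigma')\bigr)(\sigma-\sigma')\ge0
\qquad\text{on }\mathcal S\times\mathcal S .
\]
If $\rho,\rho'>0$, then by \eqref{eq:dJ} the left side is the average of $|\rho-\rho'-u(\sigma-\sigma')|^2$ over the segment joining the two points. The general case follows because each triple $(0,\sigma,0)$ is a limit of points of the graph of $\cJ$ with $\rho>0$.

The function $\psi=\bh-\bh'$ is locally Lipschitz for $0<s<1$ and vanishes for $|x|\ge\Lambda$. Test the difference of the two equations \eqref{eq:pde} against $k(s)\psi$, where $0\le k\in C_c^\infty(0,1)$. This gives
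\[
\frac12\iint k''\psi^2=\iint k\bigl(\psi_s^2+(\cJ(\rho,\sigma)-\cJ(\rho',\sigma'))\psi_x\bigr)\ge0 .
\]
Thus $\int\psi^2dx$ is convex in $s$. It is continuous on $[0,1]$ and zero at both ends, so $\psi=0$.
\end{proof}

\begin{theorem}\label{thm:shape}
Under Assumption~\ref{ass}, there is a continuous function $\bh$ on $\RR\times[0,1]$, depending only on $\bh^\pm$, such that $\bar h_n\to\bh$ uniformly and $\sup|h_n-\bh|\to0$ in probability. It has the properties in Theorem~\ref{thm:mean}\textup{(a)}. On the liquid region $\cL=\{\partial_s\bh>0\}$, its complex slope satisfies
\begin{equation}\label{eq:burgers}
u_s+uu_x=0 .
\end{equation}
\end{theorem}

\begin{proof}
The slope of $\bar h_n$ in $x$ lies in $[-1,0]$. For $s<s'$, the difference $\bar h_n(\cdot,s')-\bar h_n(\cdot,s)$ is nonnegative and $1$-Lipschitz, and its integral is at most $\Lambda(s'-s)$. It is therefore at most $\sqrt{\Lambda(s'-s)}$. So $(\bar h_n)$ is equicontinuous, and it has a single limit point by Theorem~\ref{thm:mean} and Lemma~\ref{lem:uniq}.

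The variance bound and the Lipschitz property give $h_n(x,s)\to\bh(x,s)$ in probability at each point. Monotonicity in each variable and continuity of $\bh$ make the convergence uniform.

By \eqref{eq:dJ} and \eqref{eq:pde}, on $\cL$ we have
\[
\Im(u_s+uu_x)=\pi(\rho_s+\partial_x\cJ)=0,\qquad
\Im\frac{u_s+uu_x}{u}=\pi(\sigma_s+\rho_x)=0 .
\]
Since $u$ is not real, \eqref{eq:burgers} follows.
\end{proof}

If $\mathsf s(\lfloor ny\rfloor)\to s(y)$ with $s\in C^2$ and $s'<0$, then $\tilde u(x,y)=s'(y)\overline{u(x,s(y))}$ satisfies $\tilde u_y+\tilde u\tilde u_x=(s''/s')\tilde u$. Thus the weighted Burgers equation of \cite{LKP} holds for all skew shapes.

\begin{example}
Let $\mu=\varnothing$ and $\lambda=(n^n)$. The only removable cell of $\lambda$ has content zero, so $A_i=D_i=0$ and $Z(\omega)=\omega+q/\omega$. Hence
\[
\cL=\{x^2<4s(1-s)\},\qquad
u=\frac{(1-2s)x+\ii\sqrt{4s(1-s)-x^2}}{2s(1-s)},
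\]
in agreement with \cite{PR,BBFM}.
\end{example}

\section{Height Fluctuations and the Gaussian Free Field for Arbitrary Boundaries}\label{sec:gff}

In this section Assumption~\ref{ass} is in force. We first construct the Green function of the liquid region. We then show that it describes the response of the mean height to an exponential tilt. The main result is Theorem~\ref{thm:gff}.

On the bounded open set $\cL$, in the coordinates $(x,s)$, consider
\[
\mathcal A=\operatorname{div}(\mathbf a\nabla),\qquad
\mathbf a=\frac1{\Im u}\begin{pmatrix}|u|^2&\Re u\\ \Re u&1\end{pmatrix}.
\]
Its Dirichlet form is $\iint|\phi_s+u\phi_x|^2/\Im u$. In any local complex coordinate $\zeta$ with $\zeta_s+u\zeta_x=0$, this is the usual Dirichlet integral. Thus $\mathcal A$ is the Laplacian of the conformal structure defined by $u$.

Let $\cG$ be the Dirichlet Green function of $-\mathcal A$, that is, the increasing limit of the Green functions of a smooth exhaustion of $\cL$. We set $\cG=0$ when either argument is outside $\cL$. For continuous $f$ and $0<r<1$, put
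\[
\cG_rf(x,s)=\int\cG\bigl((x,s),(y,r)\bigr)f(y)\,dy,
\qquad k_r(s)=\min(s,r)\bigl(1-\max(s,r)\bigr).
\]

\begin{lemma}[Green potentials]\label{lem:green}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item On $\cL$ we have $\pi\rho\,\mathcal A\phi=\phi_{ss}+\partial_x\bigl(2(\Re u)\phi_s+|u|^2\phi_x\bigr)$.
\item The potential $\cG_rf$ is finite and continuous on $\RR\times[0,1]$. Up to null sets, it is the only function $\phi$ such that $|\phi|\le Cs(1-s)\rho$ for some $C$ and $-\mathcal A\phi=f(x)\delta_r(s)$ in $\mathcal D'(\cL)$. Moreover, $\cG_r1=\pi k_r\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=\alpha+\ii\beta$, so that $\beta=\pi\rho$. Equation \eqref{eq:burgers} reads
\[
\beta_s=-(\alpha\beta)_x,\qquad\alpha_s=\beta\beta_x-\alpha\alpha_x .
\]
The two sides of (a) have the same second-order terms. On the left, the coefficients of $\phi_s$ and $\phi_x$ are
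\[
\beta\bigl((1/\beta)_s+(\alpha/\beta)_x\bigr)=2\alpha_x,\qquad
\beta\bigl((\alpha/\beta)_s+(|u|^2/\beta)_x\bigr)=(|u|^2)_x .
\]
This proves (a). For $\phi=k(s)\beta$, the right side of (a) equals
\[
k''\beta+2k'\bigl(\beta_s+(\alpha\beta)_x\bigr)+k\,\partial_x\bigl(\alpha\beta_s-\alpha_s\beta+|u|^2\beta_x\bigr)=k''\beta .
\]
Hence $-\mathcal A(k_r\beta)=\delta_r(s)$.

A nonnegative superharmonic function dominates the Green potential of its Riesz measure. Therefore
\[
|\cG_rf|\le\|f\|_\infty k_r\beta\le\pi\|f\|_\infty\, s(1-s)\rho .
\]
In particular $\cG$ is finite off the diagonal on each component, and $-\mathcal A\cG_rf=f\delta_r$. The potential is continuous in $\cL$ because the singularity of $\cG$ is logarithmic. By Theorem~\ref{thm:mean}(a), the function $s(1-s)\rho$ extends continuously to the closed strip and vanishes off $\cL$. This gives continuity on the whole strip.

The difference of two solutions is harmonic in $\cL$ by Weyl's lemma, and it tends to zero at $\partial\cL$. It vanishes by the maximum principle. The formula for $\cG_r1$ follows from this uniqueness.
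\end{proof}

The \emph{zero-boundary GFF} on $\cL$ is the centered Gaussian field $\Xi$ with covariance $\cG$. We write $\Xi(s,f)$ for its integral against $f$ on the slice at time $s$. Thus
\[
\EE\,\Xi(s,g)\Xi(r,f)=\int g(x)\,\cG_rf(x,s)\,dx ,
\]
and $\Xi(0,f)=\Xi(1,f)=0$. The discrete counterpart is
\[
\xi_n(s,f):=\int f(x)\bigl(H^{\nu_s}(nx)-\EE H^{\nu_s}(nx)\bigr)dx
=n\bigl(F_s(f^\flat)-\EE F_s(f^\flat)\bigr).
\]

Polynomials of bounded degree that converge uniformly also converge with their derivatives. Hence \eqref{eq:poly} and Theorem~\ref{thm:shape} give convergence of the moments of the positive measures $\partial_s\bar h_n\,dx$, and so
\begin{equation}\label{eq:weak}
\partial_s\bar h_n(x,s_n)\,dx\Longrightarrow\rho(x,s)\,dx
\qquad\text{whenever }s_n\to s\in(0,1).
\end{equation}

\begin{proposition}[Linear response]\label{prop:resp}
Let $0<s_1<\dots<s_k<1$, let $f_1,\dots,f_k$ be real and continuous, and put $X=\sum_r\xi_n(s_r,f_r)$. For every continuous $g$ and every $s\in[0,1]$,
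\[
\EE^X\xi_n(s,g)\longrightarrow\frac1\pi\sum_{r=1}^k\int g(x)\,\cG_{s_r}f_r(x,s)\,dx .
\]
\end{proposition}

\begin{proof}
Put $a=\sum\|f_r\|_\infty$ and $\phi_n=n(\EE^Xh_n-\bar h_n)$, so that $\EE^X\xi_n(s,g)=\int g\phi_n\,dx$. It suffices to prove the claim along a further subsequence of any given subsequence.

\emph{Step 1: restriction to windows.}
Set $s_0=0$ and $s_{k+1}=1$, and call $[s_r,s_{r+1}]$ a window. Under both $\PP$ and $\PP^X$, the tableau restricted to a window is conditionally uniform given $\nu_{s_r}$ and $\nu_{s_{r+1}}$. After an affine change of time it is therefore an ensemble. Since $\EE e^X\ge1$, the Cauchy--Schwarz inequality and \eqref{eq:subg} give
\[
\EE^X|F_s(f)-\EE F_s(f)|^2\le\bigl(\EE e^{2X}\bigr)^{1/2}\bigl(\EE|F_s(f)-\EE F_s(f)|^4\bigr)^{1/2}\le K\hbar^2\|f\|_\infty^2 ,
\]
with $K=K(a,\Lambda)$. So all these ensembles are $K$-concentrated. By \eqref{eq:comp},
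\begin{equation}\label{eq:phin}
|\phi_n(x,s)|\le n\bigl(\bar h_n(x,s^+)-\bar h_n(x,s^-)\bigr).
\end{equation}
In particular $\EE^Xh_n\to\bh$ uniformly, and $\int|\phi_n|\,dx\le\Lambda a/2$.

\emph{Step 2: compactness and the barrier.}
If $g$ is a polynomial of degree $N$, then $\int g\phi_n\,dx$ is continuous in $s$. By \eqref{eq:poly}, it is a polynomial of degree at most $N+1$ on each window. By Lemma~\ref{lem:an}(b), for smooth $g$ its first three derivatives on each window are bounded by $C\|g\|_{C^8}$. Pass to a subsequence along which, for every smooth $g$, it converges in $C^2$ on each closed window.

The limits are the pairings of $g$ with signed measures $\phi(\cdot,s)$, which depend weakly continuously on $s$. At each $s$ the convergence extends to continuous $g$. Since $n(s^+-s^-)\to2as(1-s)$, relations \eqref{eq:weak} and \eqref{eq:phin} show that $\phi$ has a density satisfying
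\begin{equation}\label{eq:bar}
|\phi|\le2a\,s(1-s)\rho .
\end{equation}

\emph{Step 3: the equation inside a window.}
Let $U\Subset\cL$ be open, with closure inside an open window. Relations \eqref{eq:app} and \eqref{eq:pden} keep their form under increasing affine changes of time, because $\cJ$ is quadratic in $\rho$. Theorem~\ref{thm:mean}(b) thus provides $(\rho_n,\sigma_n)$ for $\PP$ and $(\rho_n^X,\sigma_n^X)$ for $\PP^X$. Both pairs converge smoothly to $(\rho,\sigma)$, and
\[
\rho_n^X-\rho_n=\hbar\,\partial_s\phi_n+\Ow(\hbar^2),\qquad
\sigma_n^X-\sigma_n=-\hbar\,\partial_x\phi_n+\Ow(\hbar^2).
\]
These differences are $\Ow(\hbar)$. By Lemma~\ref{lem:an}(d), they are $O(\hbar^{2/3})$ on compact subsets of $U$. On such subsets, Taylor's formula gives
\[
\cJ(\rho_n^X,\sigma_n^X)-\cJ(\rho_n,\sigma_n)
=(\rho_n^X-\rho_n)\,\partial_\rho\cJ+(\sigma_n^X-\sigma_n)\,\partial_\sigma\cJ+O(\hbar^{4/3}).
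\]
The derivatives of $\cJ$ are evaluated at $(\rho_n,\sigma_n)$, and they converge smoothly to $2\Re u$ and $-|u|^2$. Subtract the two copies of \eqref{eq:pden}, divide by $\hbar$, and let $n\to\infty$. We obtain
\[
\phi_{ss}+\partial_x\bigl(2(\Re u)\phi_s+|u|^2\phi_x\bigr)=0\qquad\text{in }\mathcal D'(U).
\]

\emph{Step 4: the jump at $s_r$.}
For an integer $c$, put $\iota(c,s)=\partial_s\EE^XH^{\nu_s}(c)$. This is the sum of the densities at $s$ of the entries $T(\square)$ with $c(\square)=c$. By \eqref{eq:dens}, it equals $\exp(\hbar\sum_rf_r^\flat(\hbar c)\mathbf 1_{\{s\le s_r\}})$ times a continuous function of $s$. The derivative of $\int g\phi_n\,dx$ therefore jumps at $s_r$ by
\[
\hbar^2\sum_cg^\flat(\hbar c)\,n\bigl(1-e^{\hbar f_r^\flat(\hbar c)}\bigr)\iota(c,s_r+).
\]
The argument for \eqref{eq:weak}, applied on the closed window $[s_r,s_{r+1}]$, shows that the measures $\hbar^2\sum_c\iota(c,s_r+)\delta_{\hbar c}$ converge weakly to $\rho(x,s_r)\,dx$. So the jump tends to $-\int gf_r\,\rho(x,s_r)\,dx$.

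As a distribution-valued function of $s$, the limit $\phi$ is continuous and piecewise $C^2$. Steps 3 and 4 and Lemma~\ref{lem:green}(a) now give
\[
-\mathcal A\phi=\frac1\pi\sum_rf_r(x)\delta_{s_r}(s)\qquad\text{in }\mathcal D'(\cL).
\]
By \eqref{eq:bar} and Lemma~\ref{lem:green}(b), $\phi=\pi^{-1}\sum_r\cG_{s_r}f_r$ almost everywhere. Both sides are weakly continuous in $s$, so they agree on every slice.
\end{proof}

\begin{theorem}\label{thm:gff}
Suppose that Assumption~\ref{ass} holds. Let $f_1,\dots,f_k$ be continuous real functions, and let $s_{r,n}\to s_r$ in $[0,1]$. Then
\[
\bigl(\sqrt\pi\,\xi_n(s_{r,n},f_r)\bigr)_{r=1}^k\longrightarrow\bigl(\Xi(s_r,f_r)\bigr)_{r=1}^k
\]
in distribution, together with all joint moments and exponential moments.
\end{theorem}

\begin{proof}
First let $s_{r,n}=s_r$. Any linear combination of the observables has the form $X$ of Proposition~\ref{prop:resp}, since we may merge equal times and the height is deterministic at $s=0,1$. Let $V=\operatorname{Var}\sum_r\Xi(s_r,f_r)$. The proposition, applied to $yX$, gives
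\[
\frac{d}{dy}\log\EE e^{yX}=\EE^{yX}X\longrightarrow\frac{yV}\pi .
\]
These derivatives are uniformly bounded for $0\le y\le1$ by the proof of Lemma~\ref{lem:comp}. Hence $\EE e^X\to e^{V/(2\pi)}$. This proves convergence of the joint Laplace transforms.

To allow moving times, we show that for continuous $f$,
\begin{equation}\label{eq:equi}
\EE|\xi_n(s_n,f)-\xi_n(s_n',f)|^2\to0\qquad\text{if }s_n-s_n'\to0 .
\end{equation}
By the variance bound and uniform approximation, we may take $f$ to be a polynomial, of degree $N$. Consider $\EE\,\xi_n(s,f)\xi_n(s',f)$ on the triangle $0\le s\le s'\le1$. Conditioning on $\nu_{s'}$ or on $\nu_s$ and using \eqref{eq:poly}, we see that it is a polynomial of degree at most $N+1$ in each variable separately. By Lagrange interpolation it is a single polynomial on the triangle. These polynomials are uniformly bounded and have bounded degree, so they are uniformly Lipschitz. This proves \eqref{eq:equi}, and with it the convergence in distribution. Uniform integrability follows from \eqref{eq:subg}.
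\end{proof}

\begin{corollary}[Lecture hall tableaux]\label{cor:lht}
Suppose that Assumption~\ref{ass} holds, and let the bounds $t_n$ and the weights be arbitrary. Put
\[
\Psi_n(x,\kappa)=\sqrt\pi\bigl(H^{\lambda^{(\kappa)}}(nx)-\EE H^{\lambda^{(\kappa)}}(nx)\bigr).
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\mathsf s(\kappa_{r,n})\to s_r$ and $f_r$ is continuous for $1\le r\le k$, then the variables $\int f_r(x)\Psi_n(x,\kappa_{r,n})\,dx$ converge jointly to $\Xi(s_r,f_r)$, in the sense of Theorem~\ref{thm:gff}.
\item If $\mathsf s(\lfloor yt_n\rfloor)\to s(y)$ for almost every $y\in(0,1)$, then $\Psi_n(x,\lfloor yt_n\rfloor)$ converges in distribution to $\Xi(x,s(y))$ in $L^2\bigl((0,1);H^{-\gamma}(\RR)\bigr)$ for every $\gamma>1/2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (a) follows from Lemma~\ref{lem:red} and Theorem~\ref{thm:gff}.

For (b), the Fourier transform of $\Psi_n$ in $x$ has a uniformly bounded second moment by \eqref{eq:subg}. This moment converges pointwise by (a). Since $(1+k^2)^{-\gamma}$ is integrable, the expected squared norms converge to that of the limiting field, which is finite. By (a) and dominated convergence, the joint moments of the pairings with products $\psi(y)f(x)$, where $\psi$ is bounded and $f\in C_c^\infty$, converge to the Gaussian moments. The span of these products contains an orthonormal basis of the dual space. In the corresponding coordinates, convergence of the second moments and of the expected squared norm makes the tails uniformly small. This gives tightness and proves (b).
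\end{proof}

\begin{remark}
By Helly's theorem, the hypothesis of \textup{(b)} always holds along a subsequence. Using a step function in place of the interpolated height changes $f^\flat$ by $o(1)$ uniformly, so the limits are the same. In the setting of \cite[Section~4]{LKP}, the horizontal coordinate is $x+1$, and the map onto $\HH$ constructed there is $\zeta=x+1+(1-s)u$. It satisfies $\zeta_s+u\zeta_x=0$, so \textup{(a)} contains the GFF theorem of that paper.
\end{remark}

\begin{corollary}[Standard tableaux]\label{cor:syt}
Suppose that Assumption~\ref{ass} holds and that $\hbar^2m\to M>0$. Define $\tilde\xi_n(s,f)$ in the same way as $\xi_n(s,f)$, using the union of $\mu$ and the first $\lfloor ms\rfloor$ cells of a uniform standard tableau of shape $\lambda/\mu$. Then, jointly in distribution for finitely many $s\in(0,1)$ and continuous $f$,
\[
\sqrt\pi\,\tilde\xi_n(s,f)\longrightarrow\Xi(s,f)-\frac{\Xi(s,1)}{M}\int f(x)\rho(x,s)\,dx .
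\]
The limit is $\Xi$ conditioned on $\Xi(r,1)=0$ for all $r$.
\end{corollary}

\begin{proof}
Realize the standard tableau as the ranks of $T$. Write the $\lfloor ms\rfloor$th smallest entry of $T$ as $s+\hbar y_n$. It is a uniform order statistic, so $(y_n)$ is tight. By linearity we may assume $f\ge0$. Put $E_n(y,f)=n(F_{s+\hbar y}-F_s)(f^\flat)$, so that
\[
\tilde\xi_n(s,f)=\xi_n(s,f)+E_n(y_n,f)-\EE E_n(y_n,f).
\]
By \eqref{eq:weak} and \eqref{eq:equi}, $E_n(y,f)\to y\int f\rho\,dx$ in probability. The convergence is locally uniform in $y$ by monotonicity. Since $E_n(y_n,1)=-\xi_n(s,1)+O(\hbar)$ and $\int\rho\,dx=M$, we obtain
\[
E_n(y_n,f)+\frac{\xi_n(s,1)}M\int f\rho\,dx\longrightarrow0\qquad\text{in probability}.
\]
Also $|E_n(y_n,f)|\le\|f\|_\infty(|\xi_n(s,1)|+\hbar)$, which is bounded in $L^2$. Hence $\EE E_n(y_n,f)\to0$, and the convergence follows from Theorem~\ref{thm:gff}. Since $\cG_r1=\pi k_r\rho$, the limit is uncorrelated with every $\Xi(r,1)$. This proves the last assertion.
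\end{proof}

\appendix
\section{Standard Results Used in the Proofs}\label{app}

\begin{lemma}\label{lem:jm}
For $S\subset\{1,\dots,|\lambda|\}$, let $J_i(S)=\hbar\sum_{k\in S\setminus\{i\}}\tau_{ik}$. Let $\mathbf F(S,f)$ act on the $\mathfrak S_S$-isotypic component of $V^\lambda$ of type $\nu$ by the scalar $\hbar^2\sum_{\square\in\nu}f(\hbar c(\square))$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The eigenvalues of $J_i(S)$ have the form $\hbar c(\square)$ with $\square\in\lambda$. For $i\notin S$, we have $\mathbf F(S\cup\{i\},f)-\mathbf F(S,f)=\hbar^2f(J_i(S))$.
\item The operator $z-\hbar^2\sum_{i\in S}(z-J_i(S))^{-1}$ acts on the component of type $\nu$ by
\[
W_\nu(z)=z\prod_{\square\in\nu}\Bigl(1-\frac{\hbar^2}{(z-\hbar c(\square))^2}\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
After relabeling, $nJ_i(S)$ is a Jucys--Murphy element. It acts on Young's basis by the content of the corresponding cell \cite{OV}, which gives (a). The operator in (b) is central in the group algebra of $\mathfrak S_S$, so its eigenvalue is its normalized trace on $V^\nu$. This trace is given by Kerov's formula for the cotransition measure \cite{Ker},
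\[
\zeta-\sum_{\square\text{ removable}}\frac{|\nu|\dim(\nu\setminus\square)}{(\zeta-c(\square))\dim\nu}
=\frac{\prod_{\square\text{ addable}}(\zeta-c(\square))}{\prod_{\square\text{ removable}}(\zeta-c(\square))} .
\]
Adding a cell of content $c$ multiplies the right side by $1-(\zeta-c)^{-2}$. Now take $\zeta=nz$.
\end{proof}

\begin{lemma}\label{lem:biane}
Let $\mathfrak m$ be a positive measure on $[-\Lambda,\Lambda]$ of mass at most $\Lambda$, and let $0<q\le1/4$. Put
\[
\gamma(\omega)=\int\frac{\mathfrak m(d\xi)}{\omega-\xi},\qquad
p(\omega)=\int\frac{\mathfrak m(d\xi)}{|\omega-\xi|^2},\qquad Z=\omega+q\gamma .
\]
Then $\Im Z=(1-qp)\Im\omega$, and $Z$ maps $\{\omega\in\HH:qp<1\}$ conformally onto $\HH$. Its inverse $\Omega$ extends continuously to $\HH\cup\RR$. For $\omega\in\HH$ with $qp\le1$,
\[
|\gamma(\omega)|\le\sqrt{\Lambda/q},\qquad|Z'(\omega)|\ge c(\Lambda)\min(1,\Im\omega)^2 .
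\]
In particular, $\Im\Omega$ has a modulus of continuity depending only on $\Lambda$.
\end{lemma}

\begin{proof}
The mapping properties are proved in \cite{Bi97} for probability measures, and the mass can be absorbed into $q$. The Cauchy--Schwarz inequality gives $|\gamma|^2\le\Lambda p$ and
\[
\Re Z'=1-qp+2q(\Im\omega)^2\int\frac{\mathfrak m(d\xi)}{|\omega-\xi|^4}
\ge1-qp+\frac{8(\Im\omega)^2(qp)^2}{\Lambda}.
\]
The two bounds follow. The last assertion follows from $\min(1,\Im\Omega)^2|\Omega'|\le C$.
\end{proof}

\begin{lemma}\label{lem:an}
\leavevmode
\begin{enumerate}[label=\textup{(\alph*)}]
\item If a probability density on $[0,1]^m$ satisfies $\varrho(T\vee T')\varrho(T\wedge T')\ge\varrho(T)\varrho(T')$, then any two bounded decreasing functions have nonnegative covariance.
\item A polynomial $\Phi$ of degree $N$ with values in a normed space satisfies $\sup_{[0,1]}\|\Phi'\|\le2N^2\sup_{[0,1]}\|\Phi\|$. The $N$th Chebyshev coefficient of $f\in C^k[-\Lambda,\Lambda]$ is $O(N^{-k}\|f\|_{C^k})$.
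\item If $\Phi$ is holomorphic on $\HH$ and $|\Phi(z)|\le\delta\min(1,\Im z)^{-N}$ for an integer $N$, then $\Phi(x+\ii0)$ exists as a distribution. Its pairing with $g$ supported in a fixed interval is $O(\delta\|g\|_{C^{N+1}})$.
\item Functions on $U\subset\RR^2$ that are $\Ow(\hbar)$ and bounded in every $C^N(U)$ are $O(\hbar^{2/3})$ on compact subsets of $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is the FKG inequality for densities \cite{KR}. The first statement in (b) is A.~Markov's inequality, extended to normed spaces by duality. The second follows by integrating by parts in the Fourier coefficients of $f(\Lambda\cos\theta)$. Part (c) is \cite[Theorem~3.1.11]{Hor}. For (d), multiply by a cutoff. The result is $O(\hbar)$ in some Sobolev space $H^{-k}$ and is bounded in every $H^N$. Interpolation with $N$ large bounds its $H^2$ norm, and hence its supremum, by $O(\hbar^{2/3})$.
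\end{proof}

\end{document}
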